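\documentclass[a4paper,12pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{Rmk}{Remark}
\theoremstyle{plain}
\newtheorem{Lem}{Lemma}
\newtheorem{Prop}{Proposition}
\newtheorem*{ThmA}{Theorem A}
\newtheorem*{ThmB}{Theorem B}
\newtheorem*{ThmBs}{Theorem B*}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\e}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\av}[1]{\left\langle #1\right\rangle}

\title{Absence of a Phase Transition in the\\ Inverse-Square $O(N)$ Chain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the ferromagnetic chain of unit vectors in $\R^N$, $N\geq2$, whose
couplings decay as the inverse square of the distance. The chain is known to
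have no spontaneous magnetization, which leaves room for a low-temperature
phase with slowly decaying correlations. We prove that there is no such phase,
as Kosterlitz predicted in 1976. At every temperature the Gibbs state is unique
and the two-point function decays as the inverse square of the distance. For
the couplings $n^{-2}$ we also prove that the susceptibility is
$\exp\{(1+o(1))\pi^2\beta/(N-1)\}$ as $\beta\to\infty$, and we find the
magnetization on every exponential scale. The proof views the bonds of the
chain as random arcs and shows that they fail to cover the line.
\end{abstract}

{\footnotesize Keywords: Long-range spin chains; Covering processes;
Asymptotic freedom.}

\section{Introduction and motivation}\label{sec:intro}

Picture an infinite row of compass needles in which every pair tries to align,
with a strength that decreases with their distance $n$. If the strength is
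$n^{-\gamma}$ with $1<\gamma<2$, the row is magnetized at low temperature
\cite{KP,FILS}. If $\gamma>2$, it has a single Gibbs state at all temperatures
\cite{Geo}. The delicate case is $\gamma=2$. For Ising spins there is then a
transition \cite{FS}, at which the magnetization jumps \cite{ACCN} by an amount
that was identified only recently \cite{Bha}. For spins with a continuous
symmetry, Kosterlitz \cite{Kos} predicted that the chain is disordered at every
temperature, although it looks ordered up to exponentially large distances.
This paper proves that prediction.

To define the model, fix $N\geq2$ and \textbf{couplings} $J_{xy}=J(|x-y|)$ such
that
\begin{equation}\label{eq:J}
 J(n)\geq0\quad\text{and}\quad\limsup_{n\to\infty}n^2J(n)\leq1.
\end{equation}
Any non-negative couplings that are $O(n^{-2})$ satisfy \eqref{eq:J} after
multiplication by a constant. The \textbf{spins} $s_x=(s_x^1,\dots,s_x^N)$ are
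unit vectors. A \textbf{boundary condition} is a family $(\eta_y)_{y\in\Z}$ of
vectors of length at most one, and $\eta=0$ is called free. For $\beta>0$ and a
finite interval $\Lambda\subset\Z$, let $\mu_\Lambda^\eta$ be the probability
measure whose density with respect to the uniform measure is proportional to
\[
 \exp\Big\{\beta\sum_{\{x,y\}\subset\Lambda}J_{xy}\,s_x\cdot s_y
   +\sum_{x\in\Lambda}b_x^\eta\cdot s_x\Big\},
 \qquad b_x^\eta=\beta\sum_{y\notin\Lambda}J_{xy}\eta_y .
\]
A \textbf{Gibbs state} is a law for $(s_x)_{x\in\Z}$ that has these measures as
its conditional distributions. When it is unique, we denote its expectation by
$\av{\cdot}$, and we define the \textbf{two-point function} and the
\textbf{susceptibility} by
\[
 G(x)=\av{s_0\cdot s_x},\qquad \chi(\beta)=\sum_{x\in\Z}G(x).
\]

We now state the results, each followed by the work closest to it.

\begin{ThmA}[Single Phase]
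Let $N\geq2$ and assume \eqref{eq:J}. For every $\beta>0$ there is exactly one
Gibbs state, and there are positive constants $c_\beta,C_\beta$ such that
\[
 c_\beta\,J(|x|)\leq G(x)\leq\frac{C_\beta}{x^2}\qquad\text{for all }x\neq0.
\]
In particular, $\chi(\beta)<\infty$ for every $\beta>0$.
\end{ThmA}

Simon \cite{Sim} proved that the rotation symmetry of this chain is not
spontaneously broken. Messager, Miracle-Sol\'e and Ruiz \cite{MMR} bounded $G$
by a negative power of $\log|x|$. Neither result excludes a phase of infinite
susceptibility, like that of the planar XY model. Spohn and Zwerger \cite{SZ}
proved, for $N\leq4$, that $G$ decays like the coupling above the critical
temperature. They use inequalities of Lieb--Simon type, which take a finite
susceptibility as input. To our knowledge, even a power-law bound on $G$ at low
temperature was not available. Theorem A gives the optimal one for every $N$.

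\begin{Rmk}
For $N=2$ the chain is a lattice version of the Ambegaokar--Eckern--Sch\"on
model of a tunnel junction \cite{AES}. There a transition at finite coupling
was proposed in \cite{BS}; see \cite{HZ} for the opposite view. The problem is
also the one-dimensional counterpart of Polyakov's conjecture for the planar
nearest-neighbor models with $N\geq3$, a proof of which was announced in
\cite{OAI}. We do not use that work.
\end{Rmk}

Kosterlitz's prediction is quantitative. In our normalization, his one-loop
calculation says that the effective value of $\beta$ on the scale $L$ is
$\beta-\kappa^{-1}\log L$, where
\[
 \kappa=\frac{\pi^2}{N-1}.
\]
Order should therefore be lost on the scale $e^{\kappa\beta}$.

\begin{ThmB}[Scale of Disorder]
Let $N\geq2$. Under \eqref{eq:J},
$\limsup_{\beta\to\infty}\beta^{-1}\log\chi(\beta)\leq\kappa$.
If $J(n)=n^{-2}$, then
\[
 \lim_{\beta\to\infty}\frac{\log\chi(\beta)}{\beta}=\frac{\pi^2}{N-1}.
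\]
\end{ThmB}

The infrared bound of Fr\"ohlich, Israel, Lieb and Simon \cite{FILS} yields a
lower bound with $N$ in place of $N-1$. Thus both halves of Theorem B require a
new argument. The next result identifies the whole one-loop flow. Write
$\bar s_I$ for the average of the spins in an interval $I$, and
$\bar s_L=\bar s_{[0,L)}$.

\begin{ThmBs}[Magnetization Profile]
Let $N\geq2$, $J(n)=n^{-2}$ and $t>0$. With $L=\lceil e^{t\beta}\rceil$,
\[
 \lim_{\beta\to\infty}\av{|\bar s_L|^2}=\Big(1-\frac t\kappa\Big)_+ .
\]
\end{ThmBs}

Our covering viewpoint draws on the work of Campos and Teixeira \cite{CT} on covering a
circle by random arcs. When the arc lengths have tail $1/r$, their process
converges to that of Mandelbrot \cite{Man} and Shepp \cite{She}, which has
intensity $\alpha\,dx\,dr/r^2$. To show that arcs of small intensity leave a
point uncovered, they split them into a \emph{small world}, handled by a
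concentration bound, and a \emph{big world}, handled by a branching process.

We make a similar division for the bonds of Wolff's embedded Ising model
\cite{Wol}. Two spins are correlated only when a chain of these bonds covers
the interval between them. The bonds that matter on a given scale have
intensity $\alpha\,dx\,dr/r^2$, with $\alpha$ of order $\beta$ times the
squared magnetization on that scale. This reading of inverse-square bonds goes
back to Aizenman and Newman \cite{AN}; see also \cite{DGT}. At low temperature
$\alpha$ is large on small scales, so the main point is to show that spin waves
drive it to zero. We do this by feeding the output of Mermin's inequality
\cite{Mer} back into its own stiffness term.

Section \ref{sec:single} proves Theorem A, and Section \ref{sec:scale} proves
Theorems B and B*. Section \ref{sec:open} lists open questions. The proofs of
three standard lemmas are given in the Appendix.

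\textbf{Notations:} Intervals are intervals of $\Z$, and
$A=\max\{1,\sup_n n^2J(n)\}$. The letter $C$ denotes constants that may change
from line to line. They depend only on $N$, $J$ and the parameter $t$ under
consideration. We write
\[
 F_\ell(k)=\Big|\frac1\ell\sum_{x=0}^{\ell-1}e^{ikx}\Big|^2,\qquad
 E(k)=\sum_{n\neq0}\frac{1-\cos kn}{n^2}.
\]
Recall that $1-k^2\ell^2\leq F_\ell(k)\leq\min\{1,\pi^2/(k\ell)^2\}$ for
$|k|\leq\pi$, and that $E(k)=\pi|k|-k^2/2$ for $|k|\leq2\pi$.

\section{Single Phase}\label{sec:single}

We begin with two lemmas, one on large deviations and one on the arcs. We then
state three propositions, deduce Theorem A from them, and finally prove the
propositions.

Since $\sum_{n\geq d}n^{-2}\leq2/d$, every interval $I$ of length $\ell$
satisfies
\begin{equation}\label{eq:W}
 \beta\sum_{x\in I,\,y\notin I}J_{xy}\leq W(\ell):=4A\beta(1+\log\ell).
\end{equation}
In particular,
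\begin{equation}\label{eq:density}
 d\mu_I^\eta/d\mu_I^0\leq e^{2W(\ell)}\qquad\text{for every }\eta .
\end{equation}
Let $\psi_\ell(h)=\log\mu^0_{[0,\ell)}\big(\exp\{h\sum_xs_x^1\}\big)$. The
following quantity measures the magnetization that survives on the scale $1/h$.

\begin{Lem}\label{lem:LD}
The limit $a(h)=\lim_{\ell}\psi_\ell(h)/(h\ell)$ exists and is a non-decreasing
function from $(0,\infty)$ to $[0,1]$. If $I$ is an interval of length $\ell$,
$u>0$, $\lambda\in\R$ and $\e\in(0,1)$, then
\begin{align}
 \mu_I^0\Big(\sum_{x\in I}s_x^1\geq\lambda\Big)
   &\leq\exp\{W(\ell)+u\ell\,a(u)-u\lambda\},\label{eq:LD1}\\
 \mu_I^0\big(|\bar s_I|\geq a(u)+2\e\big)
   &\leq(3/\e)^N\exp\{W(\ell)-\e u\ell\}.\label{eq:LD2}
\end{align}
\end{Lem}

Next we define the arcs. Sample $s$ from $\mu_\Lambda^\eta$ and put
$w_x=|s_x^1|$. Given $s$, declare the pairs $\{x,y\}\subset\Lambda$ to be
\textbf{open arcs} independently, with probabilities
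\begin{equation}\label{eq:arc}
 1-\exp\{-2\beta J_{xy}(s_x^1s_y^1)_+\}\leq2\beta J_{xy}w_xw_y .
\end{equation}
Let $\PP_\Lambda^\eta$ be the joint law of spins and arcs. Write
$x\leftrightarrow y$ if $x$ and $y$ lie in the same cluster of open arcs. The
\textbf{mass} of a set $K$ is $w(K)=\sum_{x\in K}w_x$.

\begin{Lem}\label{lem:arcs}
For all $x,y\in\Lambda$, all $\eta$ and all $\lambda>0$,
\begin{align}
 \mu_\Lambda^0(s_x^1s_y^1)
   &=\EE_\Lambda^0\big(w_xw_y\ind\{x\leftrightarrow y\}\big),\label{eq:F1}\\
 |\mu_\Lambda^\eta(s_x^1)|
   &\leq\sum_{z\in\Lambda}\PP_\Lambda^\eta(x\leftrightarrow z)\,|b_z^\eta|,
   \label{eq:F2}\\
 \PP_\Lambda^0(\text{some cluster has mass}\geq\lambda)
   &\leq4\,\mu_\Lambda^0\Big(\sum_{z\in\Lambda}s_z^1\geq\lambda\Big).
   \label{eq:F3}
\end{align}
\end{Lem}

To treat all temperatures at once, we introduce a large parameter $B$ and prove
estimates that are uniform in $\beta\in(0,B]$.

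\begin{Prop}[Loss of magnetization]\label{prop:mag}
For every $t>0$,
\begin{equation}\label{eq:profile}
 \limsup_{B\to\infty}\ \sup_{\beta\leq B}\ a(e^{-tB})^2\leq(1-t/\kappa)_+ .
\end{equation}
If $t>\kappa$ and $B$ is large, then $a(e^{-tB})\leq B^{-24}$ for all
$\beta\leq B$.
\end{Prop}

For the other two propositions, fix $t>\kappa$ and put
\[
 R=\lceil B^{30}e^{tB}\rceil,\qquad\rho=B^{-20}.
\]
The intervals $I_i=[iR,(i+1)R)$ are called \textbf{blocks}, and $\Lambda$ is a
finite union of consecutive blocks. An arc is \textbf{small} if its endpoints
lie in equal or adjacent blocks, and \textbf{big} otherwise. Let
$V_i=\Lambda\cap(I_{i-3}\cup\dots\cup I_{i+3})$. A block $I_i\subset\Lambda$ is
\textbf{good} if both of the following hold, and \textbf{bad} otherwise:
\begin{enumerate}
 \item[(G1)] every cluster formed by the small open arcs inside $V_i$ has mass
   at most $\rho R$;
 \item[(G2)] no path of small open arcs inside $V_i$ joins $I_i$ to
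   $I_{i-3}\cup I_{i+3}$.
\end{enumerate}

\begin{Prop}[Small world]\label{prop:small}
If $B$ is large, then for all $\beta\leq B$, all $\Lambda$ and $\eta$, and any
$n$ distinct blocks of $\Lambda$,
\[
 \PP_\Lambda^\eta(\text{these $n$ blocks are all bad})\leq B^{-2n}.
\]
\end{Prop}

\begin{Prop}[Big world]\label{prop:big}
If $B$ is large, then for all $\beta\leq B$, all $\Lambda$ and $\eta$, and all
$x,y\in\Lambda$,
\[
 \PP_\Lambda^\eta(x\leftrightarrow y)\leq\frac{CB}{(1+|x-y|/R)^2}.
\]
\end{Prop}

\subsection{Proof of Theorem A}

\begin{proof}[Proof of Theorem A]
Fix $\beta$ and $t>\kappa$, and take $B\geq\beta$ so large that Proposition
\ref{prop:big} holds. In this proof $C'$ denotes constants that may also depend
on $\beta$ and $B$.

We obtain uniqueness by showing that boundary conditions have a bounded effect,
in the spirit of \cite{BLP}. Let $\Lambda$ be a union of consecutive blocks,
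and let $d_x$ be the distance from $x$ to $\Z\setminus\Lambda$. Then
$|b_x^\eta|\leq4A\beta/d_x$. Apply \eqref{eq:F2} and Proposition
\ref{prop:big}, treating $|z-x|\leq d_x/2$ and $|z-x|>d_x/2$ separately. This
gives $|\mu_\Lambda^\eta(s_x^1)|\leq C'/d_x$. The bound is uniform in $\eta$,
so by rotating $\eta$ we get $|\mu_\Lambda^\eta(s_x)|\leq C'/d_x$. Hence the
relative entropy $H$ satisfies, for any $\eta$ and $\xi$,
\[
 H(\mu_\Lambda^\eta|\mu_\Lambda^\xi)+H(\mu_\Lambda^\xi|\mu_\Lambda^\eta)
 =\sum_{x\in\Lambda}(b_x^\eta-b_x^\xi)\cdot
   \big(\mu_\Lambda^\eta(s_x)-\mu_\Lambda^\xi(s_x)\big)
 \leq\sum_{x\in\Lambda}\frac{C'}{d_x^2},
\]
and the last sum is bounded uniformly in $\Lambda$.

Relative entropy is jointly convex, so the same bound holds for the marginals
on $\Lambda$ of any two Gibbs states. Letting $\Lambda\uparrow\Z$, any two
Gibbs states have finite relative entropy, and so they are mutually absolutely
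continuous. Distinct extremal Gibbs states are mutually singular, and every
Gibbs state is a mixture of extremal ones \cite[Chapter 7]{Geo}. Therefore
there is at most one Gibbs state.

Limit points of the free and of the periodic finite-volume measures are Gibbs
states \cite[Chapter 4]{Geo}. So the Gibbs state exists, it is the limit of
these measures, and it is invariant under translations and rotations. By
\eqref{eq:F1} and Proposition \ref{prop:big},
\begin{equation}\label{eq:G}
 0\leq G(x)=N\lim_{\Lambda\uparrow\Z}
   \EE_\Lambda^0\big(w_0w_x\ind\{0\leftrightarrow x\}\big)
 \leq\frac{CB}{(1+|x|/R)^2}.
\end{equation}

For the lower bound, note that the conditional density of $(s_0,s_x)$ given the
other spins is at least $e^{-C\beta}$. So $s_0^1$ and $s_x^1$ both exceed $1/2$
with a probability bounded away from zero. On this event the arc $\{0,x\}$ is
open with probability at least $1-e^{-\beta J(|x|)/2}$. The equality in
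\eqref{eq:G} then gives $G(x)\geq c_\beta J(|x|)$.
\end{proof}

\subsection{Proof of Propositions \ref{prop:mag}, \ref{prop:small} and
\ref{prop:big}}

The first proposition is proved on the torus $\Z/L\Z$. There we use the
couplings $\sum_{j\in\Z}J(|x-y+jL|)$, and we add the term $h\sum_xs_x^1$ to the
exponent of the density, with $h>0$. Denote the expectation by
$\av{\cdot}_{L,h}$. For $k\in(2\pi/L)\Z\cap(-\pi,\pi]$ and $n\in\Z$, set
\[
 m=\av{s_0^1}_{L,h},\qquad G_L(n)=\av{s_0\cdot s_n}_{L,h},\qquad
 S^\alpha(k)=\frac1L\Big\langle\Big|\sum_xe^{ikx}s_x^\alpha\Big|^2
   \Big\rangle_{L,h}.
\]

\begin{Lem}[Mermin's inequality \cite{Mer}]\label{lem:mermin}
We have $G_L\geq0$ and, for $2\leq\alpha\leq N$,
\[
 m^2\leq S^\alpha(k)\Big(h+\beta\sum_{n\neq0}J(|n|)(1-\cos kn)\,G_L(n)\Big).
\]
\end{Lem}

The usual next step is to bound $G_L$ by one. We bound it instead by the
magnetization that is left on a slightly smaller scale.

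\subsubsection{Proof of Proposition \ref{prop:mag}}

\begin{proof}
Fix $\delta\in(0,1)$, and choose $n_0$ such that $J(n)\leq(1+\delta)n^{-2}$ for
$n\geq n_0$. Put
\[
 \e=B^{-50},\qquad\Delta=\frac1{(1+\delta)^2\kappa\sqrt B},\qquad
 f(q)=\frac{q^2}{q+\Delta}.
\]
We claim that, if $B$ is large in terms of $N$, $J$ and $\delta$, then for all
$\beta\leq B$ and all $u\in[e^{-B^2},1]$,
\begin{equation}\label{eq:rec}
 a\big(ue^{-\sqrt B}\big)^2\leq f\big(a(u)^2+9\e\big).
\end{equation}
To prove this, set
\[
 h=ue^{-\sqrt B},\qquad\ell=\lceil B^{60}/u\rceil,\qquad k_0=\e/\ell,\qquad
 q=a(u)^2+9\e,
\]
and work on a torus of size $L>\ell$ with field $h$. Let $\nu$ be the
probability measure that gives mass $L^{-1}\sum_{\alpha=1}^NS^\alpha(k)$ to
each frequency $k$. Then $G_L(n)=\int\cos(pn)\,\nu(dp)$ and
$\nu(\{0\})\geq m^2$.

\emph{Step 1: low frequencies.} By \eqref{eq:W}, the law of the spins in
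$[0,\ell)$ has density at most $e^{2W(\ell)+2h\ell}$ with respect to
$\mu^0_{[0,\ell)}$. We have $W(\ell)\leq CB^3$, $h\leq\e u/4$ and
$\e u\ell\geq B^{10}$. So \eqref{eq:LD2} shows that the event
$|\bar s_\ell|\geq a(u)+2\e$ has probability at most
\[
 (3/\e)^N\exp\{CB^3-B^{10}/2\}\leq\e .
\]
Hence $\int F_\ell\,d\nu=\av{|\bar s_\ell|^2}_{L,h}\leq a(u)^2+6\e$. Since
$F_\ell\geq1-\e^2$ on $[-k_0,k_0]$, it follows that
\begin{equation}\label{eq:low}
 \nu([-k_0,k_0])\leq a(u)^2+7\e .
\end{equation}

\emph{Step 2: the stiffness.} For $|k|,|p|\leq\pi$, the formula for $E$ gives
\[
 \sum_{n\neq0}\frac{(1-\cos kn)\cos pn}{n^2}
 =\frac{E(p+k)+E(p-k)}2-E(p)=\pi(|k|-|p|)_+-\frac{k^2}2 .
\]
Integrate this against $\nu$ and use $0\leq G_L\leq1$. We obtain
\[
 \sum_{n\neq0}J(|n|)(1-\cos kn)\,G_L(n)
 \leq(1+\delta)\pi|k|\,\nu([-|k|,|k|])+An_0k^2 .
\]
Suppose that $h/\e\leq|k|\leq k_0$. Then $h\leq\e|k|$ and $An_0|k|\leq\e$.
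Lemma \ref{lem:mermin} and \eqref{eq:low} therefore give
\begin{equation}\label{eq:S}
 S^\alpha(k)\geq\frac{m^2}{(1+\delta)\pi Bq\,|k|},\qquad2\leq\alpha\leq N .
\end{equation}

\emph{Step 3: the sum rule.} Inserting \eqref{eq:S} into \eqref{eq:low}, we get
\[
 q\geq m^2\Big(1+\frac{N-1}{(1+\delta)\pi Bq}\cdot
   \frac1L\sum_{h/\e\leq|k|\leq k_0}\frac1{|k|}\Big).
\]
As $L\to\infty$, the normalized sum converges to
\[
 \frac1\pi\log\frac{\e k_0}h\geq\frac{\sqrt B-161\log B}\pi
 \geq\frac{\sqrt B}{(1+\delta)\pi}.
\]
The function $h\mapsto\log\av{\exp\{h\sum_xs_x^1\}}_{L,0}$ is convex, vanishes
at zero and has derivative $Lm$. By \eqref{eq:W} it differs from $\psi_L(h)$ by
at most $2W(L)$. Hence $\liminf_Lm\geq a(h)$. We conclude that
$q\geq a(h)^2(1+\Delta/q)$, which is \eqref{eq:rec}.

\emph{Step 4: iteration.} Let $r_0=1$ and $r_{j+1}=f(r_j)$. Since
$0\leq f'\leq1$, induction in \eqref{eq:rec} gives
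\[
 a\big(e^{-j\sqrt B}\big)^2\leq r_j+9j\e\qquad\text{for }j\leq B^{3/2}.
\]
If $r\geq\Delta/\delta$, then $f(r)\leq r-\Delta/(1+\delta)$. If
$r\leq\Delta/\delta$, then $f(r)\leq r/(1+\delta)$. In particular,
\[
 r_j\leq\max\Big\{1-\frac{j\Delta}{1+\delta},\ \frac\Delta\delta\Big\}.
\]
Take $j=\lfloor t\sqrt B\rfloor$ and use that $a$ is non-decreasing. Letting
$B\to\infty$ and then $\delta\to0$ proves \eqref{eq:profile}.

If $t>\kappa$, choose $\delta$ with $(1+\delta)^3\kappa<t$. After
$\lceil(1+\delta)^3\kappa\sqrt B\rceil$ steps we have $r_j\leq\Delta/\delta$,
and after $O(\log B)$ further steps we have $r_j\leq\e$. For large $B$ this
takes fewer than $t\sqrt B$ steps in total. So
$a(e^{-tB})^2\leq(1+9t\sqrt B)\e\leq B^{-48}$.
\end{proof}

\subsubsection{Proof of Proposition \ref{prop:small}}

\begin{proof}
We first show that a block $I_i$ is bad with conditional probability at most
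$B^{-14}$, given the spins outside $V_i$. Under this conditioning the spins in
$V_i$ have law $\mu_{V_i}^\xi$ for some $\xi$. Note that $|V_i|\leq7R$,
$\log R\leq CB$ and $W(7R)\leq CB^2$.

\emph{Condition (G1).} Apply \eqref{eq:density}, \eqref{eq:F3} and
\eqref{eq:LD1} in $V_i$, with $u=e^{-tB}$ and $\lambda=\rho R$. Proposition
\ref{prop:mag} gives $7a(u)\leq\rho/2$. So (G1) fails with probability at most
\[
 4\exp\{3W(7R)-u\rho R/2\}\leq4\exp\{CB^2-B^{10}/2\}.
\]

\emph{Condition (G2).} Here we show that a cluster of small mass has too few
arcs to cover a block. Condition on all the spins, so that the arcs are
independent, and consider only small arcs. Assume that $I_{i+3}\subset\Lambda$,
and put $U=I_{i+1}\cup I_{i+2}\cup I_{i+3}$. For $z\in I_{i+1}$, let
$\mathcal E_z$ be the event that the cluster of $z$ inside $U$ meets $I_{i+3}$
and has mass at most $\rho R$.

For $x\in I_{i+2}$, let $K_x$ be the cluster of $z$ inside
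$U\cap(-\infty,x]$. On $\mathcal E_z$ we have $w(K_x)\leq\rho R$, and some open
arc joins $K_x$ to a site to the right of $x$. The arcs of the latter kind are
independent of those that determine $K_x$. So \eqref{eq:arc} gives
\[
 \PP(\mathcal E_z\mid s)\leq4AB\;\EE\Big(\ind\{w(K_x)\leq\rho R\}
   \sum_{y\in K_x}\frac{w_y}{x-y+1}\ \Big|\ s\Big).
\]
Now average over $x\in I_{i+2}$. The sets $K_x$ increase with $x$, so those of
mass at most $\rho R$ are all contained in the largest of them. For each $y$,
the sum of $1/(x-y+1)$ over the relevant $x$ is at most $1+\log2R$. Hence
\[
 \PP(\mathcal E_z\mid s)\leq4AB\rho\,(1+\log2R)\leq CB^2\rho .
\]

Suppose that (G1) holds and that a small open path inside $V_i$ joins $I_i$ to
$I_{i+3}$. Consider the last entrance of this path into $U$. It shows that, for
some $y\in I_i$ and $z\in I_{i+1}$, the arc $\{y,z\}$ is open and
$\mathcal E_z$ occurs. These two events are independent given $s$. By
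\eqref{eq:W} and \eqref{eq:arc}, the probability that there are such $y$ and
$z$ is at most $2W(R)\cdot CB^2\rho\leq CB^{-16}$. The block $I_{i-3}$ is
treated in the same way. This proves the bound $B^{-14}$ for large $B$.

Among $n$ distinct blocks, at least $n/7$ have indices in the same class modulo
$7$, and their windows $V_i$ are disjoint. Given the spins, these blocks are
bad independently, each with a probability that depends only on the spins in
its own window. Integrating over one window at a time gives the bound
$(B^{-14})^{n/7}$.
\end{proof}

\subsubsection{Proof of Proposition \ref{prop:big}}

\begin{proof}
Condition on the spins and on the small arcs. This determines which blocks are
good, and the big arcs remain independent.

Call a cluster of small open arcs a \textbf{light cell} if it meets a good
block. By (G1) and (G2), a light cell has mass at most $\rho R$ and lies within
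five consecutive blocks. In each bad block, the sites that belong to no light
cell form one \textbf{heavy cell}, if there are any. The cells partition
$\Lambda$.

Label each cell $K$ by the index $i(K)$ of the block containing its leftmost
site. Put $\theta(K)=w(K)/R$ if $K$ is light, and $\theta(K)=1$ if $K$ is
heavy. The light cells with a given label have total mass at most $5R$, so
\begin{equation}\label{eq:light}
 \sum_{K\text{ light},\ i(K)=i}\theta(K)^2\leq5\rho\qquad\text{for every }i .
\end{equation}

Say that two cells are \textbf{linked} if a big open arc joins them, or if they
are the heavy cells of two adjacent blocks. Any two distinct cells that are
joined by an open arc are linked. A big arc between cells whose labels differ
by $d\geq0$ has length at least $R\max\{1,d-5\}\geq R(1+d)/7$. Writing
$g(d)=(1+|d|)^{-2}$, we deduce from \eqref{eq:arc} that $K$ and $K'$ are linked
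with conditional probability at most
\begin{equation}\label{eq:link}
 CB\,\theta(K)\theta(K')\,g\big(i(K)-i(K')\big).
\end{equation}
Links between different pairs of cells are conditionally independent.

We now count chains of links, as for a subcritical branching process. Let
$x\in I_i$ and $y\in I_j$. If $x\leftrightarrow y$, there are distinct cells
$K_0\ni x,K_1,\dots,K_n\ni y$, each linked to the next. The case $n=0$ requires
$|i-j|\leq4$, so it contributes at most $25g(i-j)$.

For $n\geq1$, multiply the bounds \eqref{eq:link} along the sequence. The cells
$K_0$ and $K_n$ are determined by $x$ and $y$ and satisfy $\theta\leq1$.
Replacing their labels by $i$ and $j$ costs a factor of at most $25^2$. Each
intermediate cell contributes a factor $\theta^2$.

Fix the labels of the intermediate cells and their types, light or heavy. By
\eqref{eq:light}, the sum over each light cell gives a factor of at most
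$5\rho$. The heavy cells belong to distinct bad blocks. So, after taking
expectations, Proposition \ref{prop:small} gives a factor $B^{-2}$ for each of
them. Summing over labels and types,
\[
 \PP_\Lambda^\eta(x\leftrightarrow y)\leq25g(i-j)
 +25^2\sum_{n\geq1}(CB)^n(5\rho+B^{-2})^{n-1}g^{*n}(i-j).
\]
One of $|d'|$ and $|d-d'|$ is at least $|d|/2$, so
$g(d')g(d-d')\leq4g(d)\big(g(d')+g(d-d')\big)$. Hence $g*g\leq8\|g\|_1\,g$.
Since $B(5\rho+B^{-2})\to0$, the right-hand side above is at most $CB\,g(i-j)$
for large $B$. Finally, $1+|x-y|/R\leq2(1+|i-j|)$.
\end{proof}

\section{Scale of Disorder}\label{sec:scale}

The upper bounds in Theorems B and B* follow from the previous section. The
lower bounds rest on the following proposition.

\begin{Prop}[Persistence of order]\label{prop:order}
Let $J(n)=n^{-2}$, $0<t<\kappa$ and $L=\lceil e^{t\beta}\rceil$. Then
$\liminf_{\beta\to\infty}\av{|\bar s_L|^2}\geq1-t/\kappa$.
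\end{Prop}

\subsection{Proof of Theorems B and B*}

\begin{proof}[Proof of Theorem B]
Fix $t>\kappa$ and take $B=\beta$ large. Summing \eqref{eq:G} gives
$\chi(\beta)\leq C\beta R\leq C\beta^{31}e^{t\beta}$, which proves the upper
bound. Since $G\geq0$, we also have $\chi(\beta)\geq L\av{|\bar s_L|^2}$ for
every $L$. When $J(n)=n^{-2}$, Proposition \ref{prop:order} therefore gives
$\liminf_\beta\beta^{-1}\log\chi(\beta)\geq t$ for every $t<\kappa$.
\end{proof}

\begin{proof}[Proof of Theorem B*]
Fix $t'\in(0,t)$ and $\e\in(0,1)$, and put $u=e^{-t'\beta}$. By
\eqref{eq:density} and \eqref{eq:LD2}, the event $|\bar s_L|\geq a(u)+2\e$ has
probability at most $(3/\e)^N\exp\{3W(L)-\e uL\}$. This tends to zero as
$\beta\to\infty$. Apply \eqref{eq:profile}, and then let $\e\to0$ and
$t'\uparrow t$. We get $\limsup_\beta\av{|\bar s_L|^2}\leq(1-t/\kappa)_+$.
Proposition \ref{prop:order} is the matching lower bound.
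\end{proof}

\subsection{Proof of Proposition \ref{prop:order}}

From now on $J(n)=n^{-2}$. These couplings are reflection positive, so Gaussian
domination holds on tori of even size \cite{FILS}; see also \cite{Bis}. By
Theorem A it passes to the Gibbs state, in the following form. If $e$ is a unit
vector and $\varphi:\Z\to\R$ has finite support and zero sum, then
\begin{equation}\label{eq:GD}
 \Big\langle\exp\Big\{\sum_x\varphi_x\,e\cdot s_x\Big\}\Big\rangle
 \leq\exp\Big\{\frac{\|\varphi\|_*^2}{2\beta}\Big\},\qquad
 \|\varphi\|_*^2=\int_{-\pi}^\pi\frac{|\hat\varphi(k)|^2}{E(k)}\frac{dk}{2\pi},
\end{equation}
where $\hat\varphi(k)=\sum_x\varphi_xe^{ikx}$.

Used directly, \eqref{eq:GD} allows all $N$ directions to reduce the
magnetization. We must show that the radial direction does not contribute. The
first step is to make \eqref{eq:GD} hold for all directions at once.

\begin{Lem}\label{lem:Q}
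Let $D\geq2$ and $\ell\geq1$ be integers. Split an interval $I$ of length
$D\ell$ into intervals $I^1,\dots,I^D$ of length $\ell$, and put
\[
 \zeta_i=\bar s_{I^i}-\bar s_I,\qquad
 Q=\frac1D\sum_{i=1}^D\zeta_i\otimes\zeta_i,\qquad
 \tau=\frac{(1+\delta)\log D}{\pi^2\beta},
\]
where $\delta\in(0,1)$. Then the operator norm $\|Q\|$ and the vectors
$\zeta_i$ satisfy
\[
 \av{(\|Q\|-\tau)_+}\leq\frac{C_\delta}\beta,\qquad
 \av{|\zeta_i|^3}\leq C\Big(\frac D\beta\Big)^{3/2},
\]
where $C_\delta$ depends only on $N$ and $\delta$.
\end{Lem}

\begin{proof}
Fix a unit vector $e$, and let $X=(D^{-1/2}e\cdot\zeta_i)_{i\leq D}$. Then
$|X|^2=e\cdot Qe$. For $v\in\R^D$, \eqref{eq:GD} gives
$\av{\exp\{v\cdot X\}}\leq\exp\{v\cdot\Sigma v/2\}$, where the matrix $\Sigma$
is defined by
\[
 v\cdot\Sigma v=\frac{\|\varphi^v\|_*^2}\beta,\qquad
 \varphi^v=\frac1{\sqrt D}\sum_{i=1}^Dv_i
   \Big(\frac{\ind_{I^i}}\ell-\frac{\ind_I}{D\ell}\Big).
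\]

We have $\|\varphi^v\|_2^2\leq|v|^2/|I|$. As $\varphi^v$ has zero sum,
$|\hat\varphi^v(k)|\leq|k|\,|I|^{3/2}\|\varphi^v\|_2$. Use this bound for
$|k|\leq1/|I|$, Parseval's identity for the other $k$, and
$E(k)\geq\pi|k|/2$. The result is $\|\Sigma\|\leq C/\beta$. In particular,
$e\cdot\zeta_i$ is sub-Gaussian with variance parameter $CD/\beta$, which gives
the bound on the third moment.

Next, $0\leq F_\ell(k)-F_{D\ell}(k)\leq\min\{(kD\ell)^2,1,\pi^2/(k\ell)^2\}$
and $1/E(k)\leq1/(\pi|k|)+1$. Therefore
\[
 \tr\Sigma=\frac1\beta\int_{-\pi}^\pi
   \frac{F_\ell(k)-F_{D\ell}(k)}{E(k)}\frac{dk}{2\pi}
 \leq\frac{\log D+C}{\pi^2\beta}.
\]

As in \cite{HKZ}, take $v$ to be $\sqrt{2\lambda}$ times a standard Gaussian
vector and average over it. For $2\lambda\|\Sigma\|<1$ we get
\[
 \av{\exp\{\lambda|X|^2\}}\leq\det(1-2\lambda\Sigma)^{-1/2}
 \leq\exp\Big\{\frac{\lambda\tr\Sigma}{1-2\lambda\|\Sigma\|}\Big\}.
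\]
Choose $\lambda=c_\delta\beta$, with $c_\delta>0$ so small that
$(1-2\lambda\|\Sigma\|)^{-1}\leq\sqrt{1+\delta}$. Since
$y_+\leq\exp\{\lambda y\}/\lambda$,
\[
 \av{\big(e\cdot Qe-\sqrt{1+\delta}\,\tr\Sigma\big)_+}\leq\frac1{c_\delta\beta}.
\]
There is a finite set of unit vectors $e$, depending only on $N$ and $\delta$,
such that $\|Q\|\leq\sqrt{1+\delta}\,\max_e\,e\cdot Qe$ for every positive
semidefinite $Q$. Summing the last display over this set proves the lemma.
\end{proof}

The averages of $s$ over nested intervals containing a uniformly chosen site
form a martingale that ends on the unit sphere. Lemma \ref{lem:Q} bounds the
covariance of its increments. We compare this martingale with a sphere that
shrinks by mean curvature, an idea borrowed from the stochastic target problems
of Soner and Touzi \cite{ST}.

\begin{proof}[Proof of Proposition \ref{prop:order}]
Fix $D\geq2$, and fix $\delta\in(0,1)$ so small that
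$2r:=1-(1+\delta)t/\kappa>0$. Let $\tau$ be as in Lemma \ref{lem:Q}, and let
$n=\lceil\log(\beta L)/\log D\rceil$. For $0\leq j\leq n$, define
\[
 r_j=1-(N-1)j\tau,\qquad\Phi_j(v)=(r_j-|v|^2)_+^3,\qquad
 \phi_j=\av{\Phi_j(\bar s_{D^j})}.
\]
Since spins have unit length, $\phi_0=0$. Moreover $r_n\to2r$ as
$\beta\to\infty$, so we may assume that $r_j\geq r$ for all $j\leq n$.

Fix $j<n$ and apply Lemma \ref{lem:Q} with $\ell=D^j$. Write $v=\bar s_I$ and
$Y=(r_j-|v|^2)_+$. The Hessian of $\Phi_j$ is Lipschitz on the unit ball,
uniformly in $j$, and $\sum_i\zeta_i=0$. By Taylor's formula,
\begin{equation}\label{eq:taylor}
 \frac1D\sum_{i=1}^D\Phi_j(v+\zeta_i)\geq Y^3
 +\frac12\tr\big(\nabla^2\Phi_j(v)\,Q\big)-\frac CD\sum_{i=1}^D|\zeta_i|^3 .
\end{equation}
By translation invariance, the left-hand side has expectation $\phi_j$.

The Hessian is $-6Y^2\,\mathrm{Id}+24Y\,v\otimes v$. It has $N-1$ eigenvalues
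equal to $-6Y^2$, and one radial eigenvalue $-6Y^2+24Y|v|^2$. If the radial
eigenvalue is negative, then $|v|^2<Y/4$, so $Y>4r/5$, and its absolute value
is at most $6Y^2\leq8Y^3/r$. Thus the absolute values of the negative
eigenvalues sum to at most $\min\{6N,\ 6(N-1)Y^2+8Y^3/r\}$. It follows that
\[
 \frac12\tr\big(\nabla^2\Phi_j(v)\,Q\big)
 \geq-\tau\Big(3(N-1)Y^2+\frac{4Y^3}r\Big)-3N(\|Q\|-\tau)_+ .
\]
On the other hand, $\Phi_{j+1}(v)=(Y-(N-1)\tau)_+^3$, so
\[
 Y^3-3(N-1)\tau Y^2\geq\Phi_{j+1}(v)-C\tau^2,\qquad
 Y^3\leq\Phi_{j+1}(v)+C\tau .
\]
Insert these bounds into \eqref{eq:taylor}, take expectations and use Lemma
\ref{lem:Q}. We obtain
\[
 \Big(1-\frac{4\tau}r\Big)\phi_{j+1}\leq\phi_j+\frac{3NC_\delta}\beta
 +C\Big(\frac D\beta\Big)^{3/2}+\frac{C\tau^2}r .
\]
For fixed $D$ and $\delta$, the last two terms are $o(1/\beta)$. Also
$n\tau\leq1$ and $n/\beta\to t/\log D$. Iterating from $\phi_0=0$ gives
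\[
 \limsup_{\beta\to\infty}\phi_n\leq\frac{3NC_\delta\,t\,e^{4/r}}{\log D}.
\]

By Jensen's inequality, $\av{|\bar s_{D^n}|^2}\geq r_n-\phi_n^{1/3}$. Up to an
error of $2L/D^n\leq2/\beta$, the vector $\bar s_{D^n}$ is an average of
translates of $\bar s_L$. By convexity,
$\av{|\bar s_L|^2}\geq\av{|\bar s_{D^n}|^2}-4/\beta$. To finish, let
$\beta\to\infty$, then $D\to\infty$, and finally $\delta\to0$.
\end{proof}

\section{Open questions}\label{sec:open}

The results above leave several natural problems.
\begin{enumerate}
 \item Our lower bounds in Theorems B and B* use reflection positivity. Prove
   them for all non-negative couplings with $n^2J(n)\to1$.
 \item Determine the order of $e^{-\kappa\beta}\chi(\beta)$, which is expected
   to be a power of $\beta$.
 \item Prove that the free energy is analytic at every $\beta>0$.
 \item Extend Theorem A to couplings of both signs, for which the arcs
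   \eqref{eq:arc} no longer represent the correlations.
\end{enumerate}

\section{Appendix}

\subsection{Useful lemmas}

\begin{proof}[Proof of Lemma \ref{lem:LD}]
Cut $[0,n\ell)$ into $n$ intervals of length $\ell$. By \eqref{eq:W}, removing
the couplings between them changes the exponent by at most $nW(\ell)/2$. Hence
$|\psi_{n\ell}-n\psi_\ell|\leq nW(\ell)$. Exchanging the roles of $n$ and
$\ell$, we get
\[
 \Big|\frac{\psi_n}n-\frac{\psi_\ell}\ell\Big|
 \leq\frac{W(n)}n+\frac{W(\ell)}\ell .
\]
So the limit $a(h)$ exists, and $|\psi_\ell(h)-h\ell\,a(h)|\leq W(\ell)$. Each
$\psi_\ell$ is convex, even and $\ell$-Lipschitz, and it vanishes at zero. This
gives the stated properties of $a$.

Inequality \eqref{eq:LD1} is the exponential Markov inequality. For
\eqref{eq:LD2}, take an $\e$-net of the unit sphere with at most $(3/\e)^N$
points. If $|\bar s_I|\geq a(u)+2\e$, then $e\cdot\bar s_I\geq a(u)+\e$ for
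some $e$ in the net. Now use \eqref{eq:LD1} and the rotation invariance of
$\mu_I^0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:arcs}]
Condition on $(w_x)$ and on the coordinates $2,\dots,N$ of all spins. In the
joint density of signs and arcs, a closed pair contributes
$e^{-\beta J_{xy}w_xw_y}$. An open pair contributes
$2\sinh(\beta J_{xy}w_xw_y)\ind\{s_x^1s_y^1>0\}$. So, given also the arcs, the
sign of $s^1$ is constant on each cluster, and different clusters have
independent signs. The sign of a cluster $K$ has mean
$\tanh\big(\sum_{z\in K}(b_z^\eta)^1w_z\big)$.

This gives \eqref{eq:F1}, and it gives \eqref{eq:F2} because
$|\tanh y|\leq|y|$. For \eqref{eq:F3}, pick a cluster of mass at least
$\lambda$. Its sign is positive with probability $1/2$. Independently, the sum
of $s_z^1$ over the other clusters is non-negative with probability at least
$1/2$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:mermin}]
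The argument for Lemma \ref{lem:arcs} applies on the torus to any coordinate.
The signs of the clusters are then independent and have non-negative means.
Hence $\av{s_0^\alpha s_n^\alpha}_{L,h}\geq0$ for every $\alpha$, and in
particular $G_L\geq0$.

Write the density as a constant times $e^{-\mathcal H}$. Let
$T_x=s_x^1\partial/\partial s_x^\alpha-s_x^\alpha\partial/\partial s_x^1$ be
the generator of the rotations of $s_x$ in the $(1,\alpha)$ plane, and put
$T=\sum_xe^{-ikx}T_x$. Rotations preserve the uniform measure, so
$\av{TO}_{L,h}=\av{O\,T\mathcal H}_{L,h}$ for every smooth $O$. The same holds
for $\overline T$. With $O=\sum_xe^{ikx}s_x^\alpha$ we have $TO=\sum_xs_x^1$.
By the Cauchy--Schwarz inequality,
\[
 L^2m^2\leq LS^\alpha(k)\av{|T\mathcal H|^2}_{L,h}
 =LS^\alpha(k)\av{\overline TT\mathcal H}_{L,h}.
\]
A direct computation gives $\overline TTs_x^1=-s_x^1$ and
\[
 \overline TT(s_x\cdot s_y)
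 =-2\big(1-\cos k(x-y)\big)\big(s_x^1s_y^1+s_x^\alpha s_y^\alpha\big).
\]
Therefore
\[
 \frac1L\av{\overline TT\mathcal H}_{L,h}
 =hm+\beta\sum_{n\neq0}J(|n|)(1-\cos kn)
   \av{s_0^1s_n^1+s_0^\alpha s_n^\alpha}_{L,h}.
\]
The last expectation is at most $G_L(n)$, and $m\leq1$.
\end{proof}

\end{document}
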